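\documentclass{article}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\zs}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\def\cqfd{\par\nopagebreak\rightline{\vrule height 3pt width 5pt depth 2pt}\medbreak}

\newtheorem{Theorem}{Theorem}
\newtheorem{Propo}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}
\title{\bf Self-avoiding walks in three and four dimensions:\\ beyond Kesten's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $c_n$ be the number of $n$-step self-avoiding walks on $\zs^d$, and let $\mu=\lim c_n^{1/n}$. The ratio $c_n/\mu^n$ is expected to grow at most polynomially. For $d\ge3$, Kesten proved in 1964 that its logarithm is $O(n^{2/(d+2)}\log n)$. We show that
$$c_n\le \mu^n\exp\left(n^{\frac{2}{2d+1}+o(1)}\right).$$
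The exponent thus drops from $2/5$ to $2/7$ on the cubic lattice, and from $1/3$ to $2/9$ in dimension four.

The main step is a bound for walks in a box of side $R$. Their total critical weight is at most $\exp(R^{2/3+o(1)})$ in every dimension, whereas the classical unfolding argument gives $\exp(O(R))$. We obtain it by factoring walks at their highest point, as one does to count walks on the slit plane. We also prove that the critical weight of confined bridges between two points of an axis, at distance $\ell$, is at least $\exp(-\ell^{o(1)})$.
\end{abstract}

\section{Introduction}

A nearest-neighbour walk on $\zs^d$, with $d\ge2$, is {\em self-avoiding\/} if its vertices are distinct. Let $c_n$ count those that start from the origin and have $n$ steps. This sequence is submultiplicative, so that $\mu=\lim c_n^{1/n}$ exists and $c_n\ge\mu^n$. One expects $c_n/\mu^n$ to be bounded by a power of $n$. Hara and Slade proved that it is bounded when $d\ge5$~\cite{HS}, but bounding it in lower dimensions is an old problem~\cite[Chap.~3]{MS}.

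Hammersley and Welsh showed that $\log(c_n/\mu^n)=O(\sqrt n)$~\cite{HW}. Hutchcroft turned this into $o(\sqrt n)$~\cite{hutch}, and his estimate was made effective in~\cite{APPP}. On the square lattice, a power was gained for infinitely many $n$ in~\cite{DGHM}, and Lu has just obtained $o(n^{1/3})$ for all $n$~\cite{lu}. His argument uses the order in which two disjoint planar paths cross a line. For $d=3$ and $d=4$, the best bound we know of in the literature is still that of Kesten~\cite{kesten2}, \cite[Section~3.3]{MS}:
$$\log(c_n/\mu^n)=O\left(n^{2/(d+2)}\log n\right).$$
We improve it as follows.

\begin{Theorem}[The number of self-avoiding walks]\label{main}
Let $d\ge2$ and $\eps>0$. For all $n$ large enough,
$$c_n\le\mu^n\exp\left(n^{\frac2{2d+1}+\eps}\right).$$
\end{Theorem}
This is far from the conjectured polynomial bound, and it is only of interest for $d=3$ and $d=4$. The two intermediate results, Theorems~\ref{box} and~\ref{rods}, hold in all dimensions.

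Our starting point is an idea from Bousquet-M\'elou's solution of slit plane models~\cite[Section~4]{MBM}, where it is traced to an argument of Lawler~\cite{lawler} and a simplification by Schaeffer. One factors a walk at an extreme point and reads the first factor backwards. For symmetric steps, the two outer factors are then of the same kind, and each of them accounts for the square root of a known quantity. The idea does not apply to the steps of a self-avoiding walk, which are not independent. However, a self-avoiding {\em bridge\/} is a word in independent irreducible factors, and these are symmetric in the transversal directions. In other words,
\begin{center}
{\em we unfold a walk horizontally, and factor it vertically.}
\end{center}
The Hammersley--Welsh argument records the position of every fold. We shall see that the vertical motion of the walk pays for part of this information.

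\medskip
The paper is organized as follows. Section~\ref{sec-prelim} collects definitions and classical tools. The only result on self-avoiding walks that we use without proof is Kesten's identity~(\ref{kesten}).

In Section~\ref{sec-top}, we apply the factorization to bridges. We deduce that bridges whose span is nearly determined by their vertical extent have a small total weight, whatever the rule that determines it.

Section~\ref{sec-box} deals with walks in a box. We cut such a walk into groups of consecutive folds, each group reaching both the top and the bottom of what remains of the walk. Short groups are controlled by Section~\ref{sec-top}. A long group is cut at its highest point and reflected, which hides all its folds inside one bridge.

The other walks have a large diameter, and are therefore sparse. We shall lead their endpoint out of the walk along a random route. The route is paved with {\em rods}, which are confined bridges with prescribed endpoints. We estimate their weight in Section~\ref{sec-rods}, and complete the proof in Section~\ref{sec-complete}. Some questions are listed in Section~\ref{sec-further}.

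\section{Preliminaries}\label{sec-prelim}

\subsection{Self-avoiding walks: definitions and notations}

Unless otherwise stated, walks are self-avoiding, and are counted up to translation. We set $x=1/\mu$. A walk $\gamma$ with $|\gamma|$ vertices has {\em weight\/} $w(\gamma)=x^{|\gamma|}$, and the weight of a set of walks is the sum of the weights of its elements.

The coordinates of a point $y$ are $y_1,\dots,y_d$, and the unit vectors are $e_1,\dots,e_d$. Distances and diameters refer to the sup norm. A {\em column\/} is a hyperplane on which $y_1$ is constant. The {\em height\/} of $y$ is $y_2$. The {\em vertical extent\/} $\ext(\gamma)$ is the difference between the largest and the smallest height on $\gamma$. The {\em drop\/} $D(\gamma)$ is the largest value of $y_1-y'_1$, where $y'$ is visited after $y$ (or equals $y$). The letter $C$ denotes positive constants that depend only on $d$ and may change from line to line.

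\subsection{Strands and words}

A {\em strand\/} is a walk that starts in its leftmost column and ends in its rightmost column. Its {\em span\/} is the number of columns it occupies. By adding an initial step $e_1$, one identifies strands with the usual bridges.

The product of two strands is obtained by joining the end of the first to the start of the second by a step $e_1$. Every strand is, in a unique way, a product of {\em irreducible\/} strands, which we call its {\em factors}. Kesten's identity~\cite{kesten1}, \cite[Section~4.2]{MS} reads
\begin{equation}\label{kesten}
\sum_{\pi\ \rm irreducible}w(\pi)=1.
\end{equation}
Let $\pi_1,\pi_2,\dots$ be independent irreducible strands with law $w$. Then the weight of a set of strands is the expected number of integers $n\ge1$ such that $\pi_1\cdots\pi_n$ belongs to this set. The law $w$ is invariant under vertical reflection. It is also invariant under {\em reversal}, which reads a strand backwards and reflects it horizontally.

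Let $u_a$ be the weight of strands of span $a$, with $u_0=1$, and let $U(a)=u_0+\cdots+u_a$. Let $X$ be the span of $\pi_1$. Then $(u_a)$ is the renewal sequence of $X$. Hence $U$ is unbounded, and
\begin{equation}\label{renewal}
u_a\le1,\qquad U(a+b)\le U(a)+U(b),\qquad U(a)\,\PP(X>a)\le1 .
\end{equation}
The last inequality follows from $\sum_{i\le a}u_i\,\PP(X>a-i)=1$.

A {\em half-space walk\/} is a walk that starts in its leftmost column. Let us recall its Hammersley--Welsh decomposition~\cite{HW}. The first part $\beta_1$ ends at the last visit to the rightmost column. If the walk continues, the next step goes left, and the remainder starts in its own rightmost column. The second part $\beta_2$ ends at the last visit of this remainder to its leftmost column, and so on. Up to a horizontal reflection of the even ones, the parts $\beta_1,\dots,\beta_r$ are strands. They determine the walk, and its weight is the product of theirs. Each $\beta_i$ occupies all the columns of the later parts, and the spans satisfy $A_1>\cdots>A_r$.

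Finally, an arbitrary walk, cut at a leftmost vertex, gives two half-space walks that share this vertex.

\subsection{Exposed walks and loops}

A vertex is {\em extremal\/} in a walk if it maximizes or minimizes one of the coordinates on that walk. A walk is {\em exposed\/} if both its endpoints are extremal. A {\em loop\/} is a closed walk of length $\ell\ge2$ that repeats no vertex except its base point; its weight is $x^\ell$. The next lemma is proved by a gluing argument that goes back to Hammersley~\cite{ham}.

\begin{Lemma}\label{exposed}
For $t\ge2$, the loops and the exposed walks of diameter at most $t$ have total weight at most $t^C$.
\end{Lemma}
{\bf Proof.} By~(\ref{renewal}), strands of diameter at most $t$ have weight at most $t+1$. Cutting a loop at a leftmost and a rightmost vertex gives two strands, up to the direction of travel. There are at most $(t+1)^d$ choices for the base point, and this settles the case of loops.

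Up to lattice symmetries, an exposed walk is a strand, or an {\em arch\/} (both ends in the leftmost column), or a {\em turn\/} (leftmost start and highest end). Take two arches from $0$ to the same point $z$. Reflect the second in the hyperplane $y_1=-1/2$ and add two edges. This gives a loop, from which the two arches can be recovered. Similarly, take two turns from $0$ to $z$, reflect the second in $y_2=z_2+1/2$, and join their ends. This gives an arch, from which the two turns can be recovered. There are at most $(2t+1)^d$ values of $z$, so the bounds for arches and then for turns follow.
\cqfd

\section{Factoring a strand at its highest point}\label{sec-top}

\subsection{A square root}

The following lemma is a version of Sparre Andersen's estimate~\cite{SA}. An argument is needed because a factor may rise far above both its endpoints.

\begin{Lemma}\label{records}
Let $j,n\ge1$, and cut $\pi_1\cdots\pi_{(n+1)j}$ into $n+1$ blocks of $j$ factors. The probability that the last block rises strictly above all the previous ones is at most $2/\sqrt n$.
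\end{Lemma}
{\bf Proof.} Let $Y$ be the vertical displacement of a block, and let $O$ be the height of its top above the higher of its two endpoints. To avoid ties, we raise the top of each block by an independent uniform variable in $(0,1)$, which we include in $O$. This does not destroy the event under study. By reversal, $(O,Y)$ and $(O,-Y)$ have the same law. The top of a block lies at height $O+Y^+$ above its start, and at height $O+Y^-$ above its end, where $Y^\pm=\max(\pm Y,0)$.

Let $p_n(h)$ be the probability that the tops of $n$ consecutive blocks, started at height $0$, all lie below $h$. It increases with $h$ and decreases with $n$. Put $G=p_n(O+|Y|)$. Reading the first $n$ blocks backwards, we see that the required probability is at most $\EE\,p_n(O+Y^+)\le\EE G$.

Now factor a sequence of $n$ blocks at the highest one, and read the first factor backwards. This gives
$$1\ge\sum_{i=1}^n\EE\left[p_{i-1}(O+Y^+)\,p_{n-i}(O+Y^-)\right]\ge n\,\EE\left[G\,p_n(O)\right].$$
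On the other hand, by conditioning on the first block and keeping only the case $Y\le0$,
$$p_n(h)\ge p_{n+1}(h)\ge\tfrac12\,\EE\left[{\bf 1}_{O<h}\,p_n(h+|Y|)\right]\ge\tfrac12\,\EE\left[{\bf 1}_{O<h}\,G\right].$$
Let $(O',G')$ be an independent copy of $(O,G)$. The two inequalities give
$$1\ge\frac n2\,\EE\left[GG'\,{\bf 1}_{O<O'}\right]=\frac n4\,(\EE G)^2 .$$
\cqfd

\subsection{Strands whose span is prescribed by their extent}

\begin{Propo}\label{staircase}
Let $R\ge2$ and $\delta\ge1$. For each integer $h\ge0$, let $I(h)$ be a set of at most $\delta$ integers. The strands $\beta$ whose span is at most $R$ and belongs to $I(\ext(\beta))$ have total weight at most $C\delta\log^2R$.
\end{Propo}
{\bf Proof.} Let $j^+(\beta)$ be the largest number of final factors that can be deleted from $\beta$, leaving at least one, without changing the vertical extent. Define $j^-(\beta)$ in the same way with initial factors.

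For $j\ge1$, say that $n$ is {\em tight\/} if both parameters of $\pi_1\cdots\pi_n$ are less than $2j$. We claim that
\begin{equation}\label{tight}
\PP(n\hbox{ is tight})\le Cj/n .
\end{equation}
We may assume $n\ge8j$. If $j^+<2j$, the last $2j$ factors go strictly above, or strictly below, all the earlier ones. Apply Lemma~\ref{records} and its mirror image to the last $\lfloor n/4j\rfloor$ blocks of $2j$ factors. We find that $j^+<2j$ implies an event of probability at most $C\sqrt{j/n}$ that only depends on the second half of the word. By reversal, $j^-<2j$ implies a similar event for the first half. These two events are independent, and~(\ref{tight}) follows.

Reversal preserves weight, span and extent, and exchanges $j^+$ and $j^-$. At the cost of a factor $2$, we thus only count strands with $j^-\le j^+$. Fix a power of two $j\le R$. Say that $n$ is {\em valid\/} if $\pi_1\cdots\pi_n$ is one of these strands and $j-1\le j^+<2j-1$. To a valid $n$ we associate $n^\circ=n-j^+$.

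The integer $n^\circ$ determines the extent. Since distinct values of $n$ give distinct spans, at most $\delta$ valid integers have the same $n^\circ$. For $0\le i<j$, the strand $\pi_1\cdots\pi_{n^\circ+i}$ has the same extent as $\pi_1\cdots\pi_n$. Its parameter $j^+$ equals $i$, and its parameter $j^-$ is at most that of $\pi_1\cdots\pi_n$. Hence $n^\circ+i$ is tight, is at most $R$, and determines both $i$ and $n^\circ$. Consequently,
$$j\,\#\{n\hbox{ valid}\}\le\delta\,\#\{n\le R:\ n\hbox{ tight}\}.$$
By~(\ref{tight}), the expected number of valid integers is at most $C\delta\log R$. It remains to sum over $j$.
\cqfd

\section{Walks in a box}\label{sec-box}

The Hammersley--Welsh decomposition bounds the weight of half-space walks of diameter less than $R$ by $\prod_{a\le R}(1+u_a)\le2^R$. We improve this by a power in the exponent.

\begin{Theorem}[Walks in a box]\label{box}
For $d\ge2$ and $R\ge2$, the walks of diameter less than $R$ have total weight at most $\exp(CR^{2/3}\log^2R)$.
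\end{Theorem}

It suffices to consider half-space walks starting from the origin. We may assume that $R$ is an integer, and we set $\delta=\lceil R^{1/3}\rceil\ge2$. The sets $\{q\delta,\dots,(q+1)\delta-1\}$ will be called {\em windows}. Let $A_0$ be the largest integer such that $U(A_0)\le\delta^2$. By~(\ref{renewal}), every integer $A>A_0$ is at least $\delta^2$.

\subsection{Grouping the strands}

Take a half-space walk of diameter less than $R$, with parts $\beta_1,\dots,\beta_r$. Let $T_i$ and $B_i$ be the largest and the smallest height on $\beta_i\cup\cdots\cup\beta_r$, with $T_{r+1}=-\infty$ and $B_{r+1}=+\infty$.

We form groups of consecutive parts, starting from $j=1$. If $A_j\le A_0$, we stop, and call the remaining parts {\em terminal}. Otherwise, let $b\ge j$ be the smallest index such that
$$T_{b+1}<T_j\qquad\hbox{and}\qquad B_{b+1}>B_j .$$
\begin{itemize}
\item If $b\le j+1$, then $(\beta_j,\dots,\beta_b)$ is a {\em short\/} group.
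\item If $b\ge j+2$, then $(\beta_j,\dots,\beta_{b+1})$ is a {\em long\/} group. The last part is omitted if $b=r$.
\end{itemize}
We then continue with the first unused index, if there is one. The vertical extent of a group is $T_j-B_j$, and it strictly decreases from one group to the next. By minimality of $b$, we have $T_b=T_j$ or $B_b=B_j$. We choose one of these equalities, and call the corresponding height the {\em level\/} of the group. Let $v$ be the last vertex of the whole walk that lies at this level. It belongs to $\beta_b$.

A group is {\em exceptional\/} if its spans do not all lie in the same window, or if it is long and $b=r$. The other groups are {\em regular}. A walk has at most $R/\delta+2$ exceptional groups. Every group consists of an exposed walk from the start of $\beta_j$ to $v$, an exposed walk from $v$ to the end of $\beta_b$, and at most one more strand. By Lemma~\ref{exposed}, the set of all possible groups therefore has weight at most $R^C$.

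\subsection{Hiding a long group in a strand}\label{hiding}

Consider a regular long group. Let $k\in\{j,j+1\}$ have the parity of $b$, so that $b-k\ge2$. If $k=j+1$, we set $\beta_j$ aside and call it the {\em leader\/} of the group. The level of the group is $T_k$ or $B_k$. By symmetry, we describe the case where it is $T_k$, and where $\beta_k$ and $\beta_b$ go to the right. We number the columns so that $\beta_k$ occupies columns $1,\dots,A_k$. Then $\beta_b$ ends in some column $c$ with $A_b\le c\le A_k$.

We modify the portion $\beta_k,\dots,\beta_{b+1}$ of the walk in two steps.
\begin{enumerate}
\item Reflect $\beta_{b+1}$, and the step that leads to it, in the column $c$.
\item Reflect everything that comes after $v$ in the hyperplane $y_2=T_k$.
\end{enumerate}
Let $\zeta$ be the result. It has the same number of vertices as the original portion. Zigzags are also the objects that are modified in~\cite{DCH}, but here the folds are kept.

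\begin{Lemma}\label{hidden}
Assume that the spans of the group lie in the window of index $q$. Then $q\ge1$, and $\zeta$ is a strand with the following properties.
\begin{enumerate}
\item[$(a)$] Its span lies in $[2q\delta,2(q+1)\delta)$, and $A_{k+1}\le D(\zeta)<A_k$.
\item[$(b)$] It is a product $\alpha\pi\alpha'$, where $\alpha$ has span less than $\delta$, and $\pi$ is irreducible with $A_{k+1}\le D(\pi)<A_k$. The strands $\alpha$ and $\alpha'$ may be empty.
\item[$(c)$] The parts $\beta_k,\dots,\beta_{b+1}$ can be recovered from $\zeta$, the height of the start of $\beta_k$, the level of the group, and $A_{b+1}\bmod\delta$.
\end{enumerate}
\end{Lemma}
{\bf Proof.} We have $q\ge1$ because $A_j\ge\delta^2$. Up to $v$, the vertices of $\zeta$ have height at most $T_k$. After $v$, they have height greater than $T_k$. These two portions are thus disjoint. The second one consists of the image of the end of $\beta_b$, which lies in columns at most $c$, and the image of $\beta_{b+1}$, which lies in columns greater than $c$. Hence $\zeta$ is self-avoiding. It starts in column $1$ and ends in column $c+A_{b+1}$. This number lies in $[2q\delta,2(q+1)\delta)$, and so exceeds $A_k$. Therefore $\zeta$ is a strand.

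The walk $\zeta$ goes back from column $A_k$, where $\beta_k$ ends, to column $A_k-A_{k+1}<\delta$, where $\beta_{k+1}$ ends. These two vertices must belong to the same factor $\pi$. No drop can reach $A_k$, since the image of $\beta_{b+1}$ has a smaller span and lies to the right of column $c$. This proves $(a)$ and $(b)$.

For $(c)$, place $\zeta$ at the correct height, and reflect back the vertices that lie above the level. The value of $q$ is given by $D(\zeta)$, so we know $A_{b+1}$, and hence $c$. We can then undo the first reflection.
\cqfd

\subsection{Proof of Theorem~\ref{box}}

We encode a half-space walk by a {\em profile\/} and a set of {\em codes}.

The profile consists of three monotone functions. The first one, $f$, is defined on $\{0,\dots,R\}$. It sends the vertical extent of each regular short group to the index of its window. Such a monotone function exists, since extents and spans both strictly decrease along the walk. For $0\le a<A_1$, let $i(a)$ be the largest $i$ such that $A_i>a$. The two other functions are
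$$a\mapsto\lfloor T_{i(a)}/\delta\rfloor\qquad\hbox{and}\qquad a\mapsto\lfloor B_{i(a)}/\delta\rfloor .$$
Each function takes its values in a fixed set of at most $2R/\delta+2$ integers. Hence there are at most $R^{CR/\delta}$ profiles.

The codes are of five kinds: the exceptional groups, the terminal strands, the regular short groups, the leaders, and one {\em labelled strand\/} $\zeta$ for each regular long group. The label of $\zeta$ says whether the level is a top or a bottom, and gives this level and $A_{b+1}$ modulo $\delta$. There are $2\delta^2$ labels.

The profile and the (unordered) set of codes determine the walk. Indeed, attach to a labelled strand the number $D(\zeta)$, and to any other code the span of its first strand. By Lemma~\ref{hidden}$(a)$, these numbers strictly decrease along the walk, so we know the order of the codes. We then rebuild the walk from its start. When we reach a labelled strand, we know the height at which it starts. Moreover $i(D(\zeta))=k$, so that the profile and the label give its level. Lemma~\ref{hidden}$(c)$ then applies.

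We now modify the weights of two kinds of codes. A leader $\beta$ of span $A$ gets the weight $w(\beta)\,\delta^2/U(A)$, and a labelled strand gets the weight $w(\zeta)\,U(2D(\zeta))/\delta^2$. For a regular long group, $2D(\zeta)\ge A_j>A_0$, and so
$$U(2D(\zeta))\ge U(A_j)>\delta^2 .$$
Thus the product of the weights of the codes is at least the weight of the walk, whether or not the groups have leaders.

Fix the profile. The sets of exceptional groups contribute a factor at most $R^{CR/\delta}$. Let $S$ be the total weight of all possible codes of the other four kinds. The sets of such codes contribute a factor at most $e^S$. We bound $S$ one kind at a time.

\begin{itemize}
\item {\em Terminal strands\/} have total weight at most $U(A_0)\le\delta^2$.

\item {\em Regular short groups.} A group with one strand has its span in the window prescribed by $f$ and by its extent. By Proposition~\ref{staircase}, these groups weigh at most $C\delta\log^2R$. For a group with two strands, we form the product of the two. This changes no height, and the extent prescribes the span of the product up to $2\delta$ choices. A given product comes from at most $\delta$ groups. These groups therefore weigh at most $C\delta^2\log^2R$.

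\item {\em Leaders\/} weigh at most $\delta^2\sum_{1\le a\le R}u_a/U(a)\le\delta^2\log U(R)\le C\delta^2\log R$.

\item {\em Labelled strands.} Write $\zeta=\alpha\pi\alpha'$ as in Lemma~\ref{hidden}. We have $\delta\le D(\pi)<R$ and $D(\zeta)\le2D(\pi)$. The strands $\alpha$ weigh at most $\delta$. Given $\alpha$ and $\pi$, the index $q$ is known, so there are $2\delta$ possible spans for $\alpha'$. By~(\ref{renewal}), these codes weigh at most
$$2\delta^2\cdot\delta\cdot2\delta\cdot\delta^{-2}\sum_{\pi:\ 1\le D(\pi)<R}w(\pi)\,U(4D(\pi)).$$
The span of $\pi$ exceeds $D(\pi)$. Hence the terms with $2^i\le D(\pi)<2^{i+1}$ contribute at most $\PP(X>2^i)\,U(8\cdot2^i)\le8$ to the sum. The total is at most $C\delta^2\log R$.
\end{itemize}
Summing over profiles, we find that half-space walks of diameter less than $R$ have weight at most
$$\exp\left(C(R/\delta)\log R+C\delta^2\log^2R\right).$$
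The theorem follows from our choice of $\delta$.
\cqfd

\section{Rods}\label{sec-rods}

A {\em rod of length $\ell$} is a strand from $0$ to $(\ell-1)e_1$ that stays within distance $\ell$ of the first axis. We also use rods in the other coordinate directions. The only rod of length $1$ is a single vertex. Let $r_\ell$ be the weight of rods of length $\ell$, and let
$$\Phi(t)=\max_{1\le\ell\le t}\log(1/r_\ell).$$
A product of rods is a rod. Hence $r_{\ell+\ell'}\ge r_\ell r_{\ell'}$, and $\Phi(mt)\le m\Phi(t)$ for positive integers $m$ and $t$.

\begin{Theorem}[The weight of rods]\label{rods}
For $d\ge2$ and $\eps>0$, there is a constant $C_\eps$ such that $\Phi(t)\le C_\eps t^\eps$ for all $t\ge1$.
\end{Theorem}

\subsection{Following a route}

A {\em route\/} is a walk $\Gamma$, together with a partition of its vertices into at least two consecutive straight segments, its {\em legs}. Let $\Omega$ be a finite non-empty set of obstacles. For $y\in\Gamma$, let $\rho(y)$ be the distance from $y$ to the union of $\Omega$ and the legs that do not contain $y$. The {\em cost\/} of the route is
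$$Q=\sum_{y\in\Gamma}\frac1{1+\rho(y)} .$$
The construction below adapts the size of the rods to the available room, as in a Whitney decomposition.

\begin{Lemma}\label{follow}
There is a set of walks with the same endpoints as $\Gamma$, of weight at least $\exp(-CQ\,\Phi(|\Gamma|))$, with the following properties. Each walk consists of rods laid along the legs. A rod that starts at $y\in\Gamma$ stays within distance $\rho(y)/4$ of $y$. In particular, the walk only meets $\Omega$ at points of $\Gamma\cap\Omega$, and there are at most $Q$ such points.
\end{Lemma}
{\bf Proof.} Cut each leg into consecutive segments, a segment starting at $y$ having $\max(1,\lfloor\rho(y)/4\rfloor)$ vertices. The last segment of the leg is shortened if necessary. Replace each segment by an arbitrary rod with the same endpoints. This rod stays within distance $\rho(y)/4$ of $y$.

Rods on the same leg occupy different values of the coordinate along that leg. Rods that start at points $y,y'$ of different legs are disjoint, because $\rho(y)$ and $\rho(y')$ are at most $\dist(y,y')$. We thus obtain a self-avoiding walk, which determines the rods.

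Along a leg, $\rho$ is $1$-Lipschitz, so every segment that was not shortened contributes at least $1/10$ to $Q$. Every leg contains a vertex with $\rho\le1$. Hence there are at most $CQ$ rods, each of length at most $|\Gamma|$.
\cqfd

\subsection{Pieces of a given size}

Let $s\ge2$ and $t\ge10^5s$ be integers. A walk is {\em $s$-monotone\/} if each coordinate either never decreases by $2s$ or more, or never increases by $2s$ or more, between two vertices. An endpoint $p$ of a walk is {\em free\/} if the walk avoids a wedge
\begin{equation}\label{wedge}
\{y:\ \langle y-p,e\rangle>4\,|y_i-p_i|\},
\end{equation}
for some index $i$ and some $e=\pm e_m$ with $m\ne i$. Extremal endpoints are free. Consider the following two families:
\begin{itemize}
\item ${\cal P}_1$ consists of the exposed walks with diameter in $[s,t]$;
\item ${\cal P}_2$ consists of the $s$-monotone walks with two free endpoints and diameter in $[t/8,t]$.
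\end{itemize}

\begin{Lemma}\label{pieces}
We have $w({\cal P}_1)+w({\cal P}_2)\ge x$.
\end{Lemma}
{\bf Proof.} We show that every strand of diameter at least $s$ can be cut, at some of its vertices, into walks of ${\cal P}_1\cup{\cal P}_2$. If the inequality failed, the weight of all strands would then be bounded by a convergent geometric series, plus a finite sum. This is impossible, as $U$ is unbounded.

First cut the strand into as many exposed walks of diameter at least $s$ as possible. We claim that each piece $\gamma$ is $s$-monotone. Suppose that some coordinate decreases by at least $2s$, and let the largest decrease go from $y$ to $y'$. Then $y$ maximizes this coordinate up to the time of $y'$, and $y'$ minimizes it from the time of $y$ onwards. Let $\gamma'$ be the part of $\gamma$ up to $y$, and $\gamma''$ the part from $y'$ onwards.

If $\gamma'$ and $\gamma''$ both have diameter at least $s$, we can cut $\gamma$ at $y$ and $y'$. If only $\gamma'$ does, then $y$ maximizes the coordinate on the whole of $\gamma$, and we can cut at $y$. If only $\gamma''$ does, we can cut at $y'$. All three cases contradict maximality. So both diameters are less than $s$, and the coordinate is smaller at the end of $\gamma$ than at its start. In the same way, an increase of $2s$ forces the opposite inequality. The claim follows.

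The pieces of diameter at most $t$ belong to ${\cal P}_1$. Now take an $s$-monotone walk with free endpoints and diameter $\Delta>t$. Assume for instance that the values of $y_1$ fill $[c-\Delta/2,c+\Delta/2]$. The two endpoints lie within $2s$ of opposite ends of this interval. Let $p$ be a vertex that maximizes $y_2-4|y_1-c|$. Comparing it with a vertex such that $|y_1-c|\le1/2$, we get $|p_1-c|\le(\Delta+2)/4$. Thus $p$ cuts the walk into two walks of diameter at least $t/8$. Moreover, every vertex satisfies $y_2-p_2\le4|y_1-p_1|$, so $p$ is a free endpoint of both. We repeat this until all diameters are at most $t$, and obtain walks of ${\cal P}_2$.
\cqfd

\subsection{Proof of Theorem~\ref{rods}}

We first show that there is an integer $\ell\in[2t,32t]$ such that
\begin{equation}\label{onescale}
\log(1/r_\ell)\le C\left(t/s+\Phi(s)\right)\log t .
\end{equation}
Observe that two strands with the same endpoints give a strand that starts and ends on the first axis: reverse the signs of $y_2,\dots,y_d$ in the second one, and take the product. We call this {\em pairing}. By Lemma~\ref{pieces}, there are two cases.

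\medskip\noindent
{\em First case: $w({\cal P}_1)\ge x/2$.} Cut each walk of ${\cal P}_1$ at two vertices that realize its diameter. The two outer parts are exposed. The middle part is, up to symmetry, a strand whose span $a\in[s,t+1]$ exceeds its diameter. By Lemma~\ref{exposed}, these strands have weight at least $t^{-C}$, and the same holds for those with a suitable fixed endpoint. Pairing gives $r_{2a}\ge t^{-C}$ for some $a$. We take products of $\lceil t/a\rceil$ such rods, and obtain~(\ref{onescale}).

\medskip\noindent
{\em Second case: $w({\cal P}_2)\ge x/2$.} Let $\gamma\in{\cal P}_2$ start at $p$. By symmetry, assume that its diameter is realized by the first coordinate, and that this coordinate never decreases by $2s$. Let~(\ref{wedge}) be a wedge at $p$ that $\gamma$ avoids. Since $\gamma$ is $s$-monotone, there is a direction $e'=\pm e_i$ such that $\langle y-p,e'\rangle<2s$ on $\gamma$. If $i=1$, we take $e'=-e_1$.

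From $p$, take $40s$ steps $e$, then $100s$ steps $e'$, then $300s$ steps $-e_1$. After removing $p$, this is a route with two or three legs. We take $\Omega=\gamma$. The $m$th point of the first leg is at distance at least $m/5$ from $\gamma$. The later points are at distance at least $2s$ from $\gamma$: the wedge guarantees this for the first $4s$ steps $e'$, and the choice of $e'$ does afterwards. The cost of the route is thus at most $C\log s$.

Lemma~\ref{follow} gives extensions of $\gamma$ beyond $p$, of weight at least $\exp(-C\Phi(s)\log s)$. They avoid $\gamma$, stay within distance $500s$ of $p$, and finish at a leftmost vertex. We extend $\gamma$ to the right at its other end in the same way. The two extensions are far apart, since $t\ge10^5s$. The result is a strand of span at least $t/8$ and diameter less than $2t$, and it determines $\gamma$ once the lengths of the two extensions are known.

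These strands therefore have weight at least $\exp(-C\Phi(s)\log t)$, and again we may fix their endpoint. A product of eight pairs is a rod whose length lies in $[2t,32t]$. This proves~(\ref{onescale}).

\medskip
Now fix $\eps\in(0,1)$. Given a large integer $L$, apply~(\ref{onescale}) with $t=\lfloor L/32\rfloor$ and $s=\lfloor t^{1-\eps/2}\rfloor$. The length $\ell$ lies in $[L/17,L]$. We repeat this with $L-\ell$, and finish with rods of length $1$ when the remainder is less than a constant depending on $\eps$. There are $O(\log L)$ rounds. Hence, for $L$ large enough,
$$\Phi(L)\le C\left(L^{\eps/2}+\Phi(L^{1-\eps/2})\right)\log^2L .$$
The bound $\Phi(L)\le C_\eps L^\eps$ follows by induction on $L$.
\cqfd

\section{The complete bound}\label{sec-complete}

Let $2\le R\le n$ be integers, and set
$$M=(n/R)^{1/(d-1)} .$$
We denote by ${\cal B}(p,s)$ the ball of centre $p$ and radius $s$. A half-space walk with at most $n$ vertices, ending at $p$, is {\em sparse\/} if it has at most $6ns/R$ vertices in ${\cal B}(p,s)$, for every $s\ge1$.

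\begin{Lemma}\label{split}
Every half-space walk $\omega$ with at most $n$ vertices and diameter at least $R$ can be cut at a vertex into a sparse walk, followed by a walk of diameter less than $R$.
\end{Lemma}
{\bf Proof.} Let $\omega'$ be the longest final portion of $\omega$ of diameter less than $R$. Some coordinate $y_k$ takes $R$ consecutive values on $\omega'$. Suppose that for each such value $z$, there is $s_z\ge1$ such that more than $6ns_z/R$ vertices of $\omega$ satisfy $|y_k-z|\le s_z$. The intervals $[z-s_z,z+s_z]$ cover a set of length at least $R$. By the Vitali covering lemma, some of them are disjoint and have total length at least $R/3$. Then $\omega$ has more than $n$ vertices, a contradiction. So some value $z$ has no such $s_z$, and we cut $\omega$ at a vertex of $\omega'$ where $y_k=z$.
\cqfd

\begin{Propo}\label{sparse}
Sparse walks have total weight at most $\exp\left(CM\,\Phi(n)\log^3n\right)$.
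\end{Propo}
{\bf Proof.} Let $\omega$ be a sparse walk ending at $p$. We first construct a cheap route out of $\omega$, with $\Omega=\omega$.

Let $J$ be the smallest integer such that $2^J\ge n$. For $0\le j\le J$, choose $z^{(j)}$ uniformly in
$$p+\{2\cdot2^j,\dots,3\cdot2^j-1\}^d,$$
these points being independent. Go from $p$ to $z^{(0)}$, then to $z^{(1)}$, and so on, each time adjusting the coordinates in the order $1,\dots,d$. From $z^{(J)}$, go in direction $e_1$ up to the column $p_1+10\cdot2^J$. After removing $p$, this gives a route $\Gamma$ with at most $Cn$ vertices and $C\log n$ legs. All coordinates increase along it. Hence the distance from a point to the other legs is at least $1/d$ times its distance to the ends of its own leg, and
$$Q\le C\log^2n+\sum_{y\in\Gamma}\frac1{1+\dist(y,\omega)} .$$
The portions before $z^{(0)}$ and after $z^{(J)}$ contribute at most $C$ to the last sum.

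Fix $s=2^j$ with $j<J$. The portion from $z^{(j)}$ to $z^{(j+1)}$ lies in ${\cal B}(p,6s)$. On each of its legs, $d-1$ coordinates are independent and uniform on at least $s$ values. So it contains any given point with probability at most $Cs^{1-d}$.

For an integer $t\in[1,s]$, let $N(t)$ be the number of points of ${\cal B}(p,6s)$ within distance $t$ of $\omega$. Choose a maximal set of vertices of $\omega\cap{\cal B}(p,7s)$ whose mutual distances exceed $2t$. If there are at least two of them, the ball of radius $t$ around each one contains at least $t$ vertices of $\omega$. These balls are disjoint and lie in ${\cal B}(p,8s)$. As $\omega$ is sparse, the set has at most $Cns/(Rt)$ elements. This bound also holds when there is only one. Therefore
$$N(t)\le C\min\left(s^d,\ M^{d-1}s\,t^{d-1}\right)\le CM\,t\,s^{d-1},$$
where we have taken the geometric mean with exponents $\frac{d-2}{d-1}$ and $\frac1{d-1}$. Summing over the powers of two $t\le s$, we get
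$$\sum_{y\in{\cal B}(p,6s)}\frac1{1+\dist(y,\omega)}\le CMs^{d-1}\log n .$$
The expected contribution of the $j$th portion to $Q$ is thus at most $CM\log n$. We can therefore fix, for each $\omega$, a route of cost at most $Q_0=\lceil CM\log^2n\rceil$.

Lemma~\ref{follow} now gives a set of walks $\eta$ that start at $p+e_1$ and meet $\omega$ at most $Q_0$ times. Its weight is at least $\exp(-CQ_0\Phi(n))$. Along $\Gamma$, we have $y_1-p_1\ge\dist(y,p)/2\ge\rho(y)/2$, so that $\eta$ stays to the right of $p$. Moreover, $\eta$ ends to the right of $\omega$, in its own rightmost column.

Join $\omega$ to $\eta$, and erase the loops of this path in chronological order, as in~\cite{lawler}. A loop can only be closed when $\eta$ steps on $\omega$. We obtain a strand and at most $Q_0$ loops, all of diameter at most $Cn$, whose weights have product $w(\omega)w(\eta)$. The pair $(\omega,\eta)$ is determined by the strand, the loops, the times at which they are closed, and $|\omega|$. Indeed, the closing times and the lengths of the loops tell us which steps belong to which loop. There are at most $(Cn)^d$ choices for each time. By Lemma~\ref{exposed},
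$$\sum_{\omega\ \rm sparse}w(\omega)\,\exp(-CQ_0\Phi(n))\le n^{CQ_0}.$$
Since $\Phi(n)\ge\log\mu\ge\log2$, the proposition follows.
\cqfd

\noindent{\bf Proof of Theorem~\ref{main}.} Let $H_n$ be the weight of half-space walks with at most $n$ vertices. By Lemma~\ref{split}, Proposition~\ref{sparse} and Theorem~\ref{box},
$$\log H_n\le C\,(n/R)^{1/(d-1)}\,\Phi(n)\log^3n+CR^{2/3}\log^2R .$$
We choose $R=\lceil n^{3/(2d+1)}\rceil$. Then $(n/R)^{1/(d-1)}$ and $R^{2/3}$ are both of order $n^{2/(2d+1)}$. By Theorem~\ref{rods}, $\Phi(n)=n^{o(1)}$. Finally, cutting an $n$-step walk at a leftmost vertex gives $c_nx^{n+2}\le H_{n+1}^2$.
\cqfd

\section{Further directions}\label{sec-further}

\subsection{A better exponent in a box}
Suppose that Theorem~\ref{box} holds with $R^{\theta+o(1)}$ in the exponential. The proof above then gives Theorem~\ref{main} with the exponent
$$\frac{\theta}{1+(d-1)\theta}.$$
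The classical value $\theta=1$ corresponds to $1/d$, and $\theta=1/2$ would give $1/(d+1)$. In Section~\ref{sec-box}, the short groups with one strand only cost $\delta\log^2R$, which is compatible with $\theta=1/2$. The loss comes from the larger groups. Can a group with two strands be hidden, together with its neighbours, as in Section~\ref{hiding}? Note also that we have used a single transversal direction.

\subsection{Lower bounds for bridges and polygons}
The Hammersley--Welsh argument preserves the length. It therefore also bounds from below the number of bridges and polygons of a given length. Our rods have prescribed endpoints, but no prescribed number of steps. It would be interesting to obtain the corresponding lower bounds with the exponent $2/(2d+1)$.

\end{document}
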